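\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\tb{\mathit{tb}}
\def\mtb{\overline{\mathit{tb}}}
\def\HKh{\mathit{HKh}}
\def\vol{\operatorname{vol}}
\def\spn{\operatorname{span}}

\begin{document}

\title{A stick number bound from Legendrian links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest arc index of a polygonal link with $N$ edges is $N^{3/2+o(1)}$, as is the largest hyperbolic volume. It follows that every nonsplit alternating link with crossing number $c$ has stick number at least $c^{2/3-o(1)}$. The previous bound, even for $(2,c)$ torus knots, was of order $c^{1/2}$.
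\end{abstract}

\maketitle

\section{Introduction}

The \textit{stick number} $s(L)$ of a link $L$ is the least number of edges in a polygonal representative of $L$ in $\R^3$. Upper bounds on $s$ come from constructions, but lower bounds are scarce. For a nontrivial knot $K$ with crossing number $c(K)$, the standard estimates are the following:
\begin{itemize}
\item $s(K)\geq\sqrt{2c(K)}$, due with sharper lower order terms to Negami \cite{Neg} and Calvo \cite{Cal};
\item $s(K)$ is at least twice the superbridge index, and hence at least twice the bridge index \cite{Jin};
\item $s(K)\leq\frac32(c(K)+1)$ \cite{HO}.
\end{itemize}

The first bound just counts the crossings in a projection of a polygon. It has the right order for the torus knots $T(p,p+1)$ \cite{Jin}, but it appears to be very poor for alternating knots. For $T(2,n)$, numerical evidence suggests that the stick number is $\lfloor\frac23(n+1)\rfloor+4$; see \cite{Klotz}. However, the superbridge index of these knots is bounded \cite{Kui}, and to our knowledge it has not been ruled out that $O(\sqrt n)$ sticks suffice.

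The same crossing count shows that a link with $N$ sticks has hyperbolic volume $O(N^2)$. By \cite{BP} it also has \textit{arc index} $O(N^2)$, where the arc index $\alpha(L)$ is the least size of a grid diagram of $L$. In this paper we find the true exponent in both estimates, and we show that Negami's bound has the wrong order for alternating links.

Our starting point is Ng's work on the maximal Thurston--Bennequin number $\mtb$ \cite{Ng}. Ng showed that a Legendrian representative forces Khovanov homology to vanish on one side of a line. By redrawing planar graphs with horizontal and vertical segments, he showed that this line is attained for alternating links. Thus a link cannot be both Khovanov-wide and cheap to make Legendrian. We prove that polygons are cheap to make Legendrian, also by redrawing them with horizontal and vertical segments. For $N\geq3$, write
\[
\Phi(N)=N^{3/2}e^{A\sqrt{\log N}},
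\]
where $A$ is a sufficiently large absolute constant.

\begin{theorem}[stick bound]\label{thm:main}
Let $L$ be an oriented polygonal link with $N$ edges, and let $w$ be the writhe of any regular projection of $L$. Then
\[
\mtb(L)\geq w-\Phi(N).
\]
\end{theorem}

Let $\HKh^{i,j}$ denote rational Khovanov homology in quantum grading $i$ and homological grading $j$.

\begin{corollary}\label{cor:arc}
With $L$, $N$ and $w$ as above, $\HKh^{i,j}(L)=0$ unless $|i-j-w|\leq\Phi(N)$. Furthermore, $\alpha(L)\leq2\Phi(N)$.
\end{corollary}

\begin{theorem}\label{thm:alt}
There is an absolute constant $B$ such that every nonsplit alternating link $L$ with crossing number $c\geq2$ satisfies
\[
s(L)\geq c^{2/3}e^{-B\sqrt{\log c}}.
\]
The same inequality holds for any link with thin Khovanov homology, if $c\geq2$ is taken to be the span of its Jones polynomial.
\end{theorem}

In particular, $s(T(2,n))\geq n^{2/3-o(1)}$. The second statement covers all quasi-alternating links \cite{MO}. Our last result says that the exponent in Theorem~\ref{thm:main} is correct.

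\begin{theorem}\label{thm:sharp}
Let $\alpha_N$ be the largest arc index of a link with stick number at most $N$, and let $V_N$ be the largest volume of a hyperbolic such link. There is an absolute constant $C$ such that, for large $N$,
\[
\frac{N^{3/2}}{C\log N}\leq\alpha_N\leq2\Phi(N),
\qquad
\frac{N^{3/2}}{C}\leq V_N\leq C\,\Phi(N)\log N.
\]
Thus $\alpha_N$ and $V_N$ are both $N^{3/2+o(1)}$.
\end{theorem}

We do not prove the expected linear lower bound for the stick number of alternating links. Theorem~\ref{thm:sharp} shows that it cannot follow from an inequality between stick number and arc index valid for all links. Our estimates are asymptotic, and we claim no new values for small knots.

The closest earlier result in knot theory is probably Diao's lower bound for the ropelength of alternating knots \cite{Diao}, where length plays the role of the number of edges. Straightness is harder to exploit than length, since one stick can pass close to many others. For this we use Guth's polynomial partitioning theorem \cite{Guth}, together with the level function and recursion that Aronov and Sharir \cite{AS} devised to eliminate depth cycles among lines. They bound the number of cuts needed to produce a depth order. Here we must also bound how far apart in that order the resulting pieces lie.

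In Section~\ref{sec:bound} we reduce Theorem~\ref{thm:main} to a statement about lines in space, and deduce Corollary~\ref{cor:arc} and Theorem~\ref{thm:alt}. The statement about lines is proved in Section~\ref{sec:layer}. Section~\ref{sec:examples} gives the examples needed for Theorem~\ref{thm:sharp}.

\section{The stick bound}\label{sec:bound}

We begin with the results that we quote. Let $\bar L$ be the mirror of $L$, and let $V_L$ and $\sigma(L)$ be its Jones polynomial and signature. Ng \cite{Ng} proved that
\begin{equation}\label{eq:ng1}
\HKh^{i,j}(L)=0\quad\text{for } i-j<\mtb(L),
\end{equation}
and that, for $L$ alternating and nonsplit,
\begin{equation}\label{eq:ng2}
\mtb(L)=\operatorname{min\text{-}deg}V_L+\sigma(L)/2-1.
\end{equation}
Dynnikov and Prasolov \cite{DP} proved that a grid diagram of least size maximizes $\tb$ both for the link and for its mirror, so that
\begin{equation}\label{eq:dp}
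\alpha(L)=-\mtb(L)-\mtb(\bar L).
\end{equation}

Call the $z$ direction in $\R^3$ \textit{vertical}. We say that $p'$ lies \textit{above} $p$ if the two points are on the same vertical line and $p'$ is strictly higher.

\begin{definition}
Let $\mathcal E$ be a finite set of nonvertical lines or line segments. A \textit{layering} of $\mathcal E$ assigns to each $e\in\mathcal E$ a function $\ell_e\colon e\to\Z$, locally constant away from finitely many points, such that
\[
\ell_{e'}(p')>\ell_e(p)\quad\text{whenever $p'\in e'$ lies above $p\in e$.}
\]
The layering has \textit{size} at most $M$ if each $\ell_e$ takes values in $[0,M]$ and has total variation at most $M$.
\end{definition}

\begin{proposition}\label{prop:layer}
For any set of at most $N$ lines in $\R^3$, where $N\geq3$, a generic choice of vertical direction admits a layering of size $N^{1/2}e^{O(\sqrt{\log N})}$. The implied constant is absolute.
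\end{proposition}

We postpone the proof to Section~\ref{sec:layer}. The link with contact geometry is the following lemma.

\begin{lemma}\label{lem:leg}
Let $L$ be an oriented polygonal link with $N$ edges whose vertical projection is a regular diagram $D$ of writhe $w$. If the edges of $L$ have a layering of size at most $M$, where $M\geq1$, then $L$ has a Legendrian representative with $|\tb-w|\leq6NM$.
\end{lemma}

\begin{proof}
We use the contact form $\beta=\cos z\,dx-\sin z\,dy$. In the global coordinates
\[
X=z,\qquad Y=-x\sin z-y\cos z,\qquad Z=x\cos z-y\sin z,
\]
we have $\beta=dZ-Y\,dX$. This change of coordinates preserves orientation, so $\ker\beta$ is the standard contact structure. Its Reeb field is $\nu=\partial_Z=(\cos z,-\sin z,0)$. Every vertical segment is Legendrian, and a horizontal segment is Legendrian exactly when it is perpendicular to $\nu$ at its height.

First we tidy the layering. On each edge, retain only the values of $\ell_e$ at the crossings of $D$. Where consecutive values differ, switch from one to the next at a single point between the two crossings. On an edge with no crossings, use the value $0$. This does not increase the size. Cut $D$ at its vertices and at the switching points. The result is a set of straight pieces, each carrying an integer label, and at every crossing the overstrand has the larger label. There are at most $N+NM$ cut points. The differences $\Delta\ell$ between the labels on the two sides of a cut point satisfy $\sum|\Delta\ell|\leq2NM$, with at most $NM$ coming from the switching points and at most $NM$ from the vertices.

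A piece with label $\ell$ is perpendicular to $\nu$ at exactly one height in $[\pi\ell,\pi(\ell+1))$. Lift it to that height. Over each cut point, join the two adjacent lifted pieces by a vertical segment, which has length $\lambda\leq\pi(|\Delta\ell|+1)$. We obtain a piecewise smooth Legendrian link $\Lambda$. It projects onto $D$ with the correct crossings, so it has the link type of $L$.

We may round the corners of $\Lambda$ in its projection to the $XY$ plane, by arbitrarily small changes that preserve $\int Y\,dX$ and create no local double points. This gives a smooth Legendrian link of the same type. Its Thurston--Bennequin number is the linking number of $\Lambda$ with $\Lambda'=\Lambda+\epsilon\nu$, for small $\epsilon>0$.

This linking number is half the signed count of crossings between the vertical projections of $\Lambda$ and $\Lambda'$. Each horizontal piece of $\Lambda'$ projects to a parallel copy of a piece of $D$, at distance $\epsilon$. Near each crossing of $D$ we therefore see two crossings of the same sign, and together these contribute $w$.

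All other crossings occur near cut points. There the push-off of the vertical segment projects to a circular arc of radius $\epsilon$ and angle $\lambda$, centered at the cut point. This arc meets each of the two adjacent pieces of $D$ at most $\lambda/2\pi+1$ times. In addition, the parallel copy of each of these two pieces meets the other piece at most once. So the cut point contributes at most $\lambda/2\pi+2$ in absolute value, and
\[
|\tb-w|\leq\sum\Big(\frac{|\Delta\ell|}{2}+\frac52\Big)\leq NM+\frac52(N+NM)\leq6NM.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:layer} to the lines spanned by the edges of $L$. We can choose the vertical direction so close to the given direction of projection that the projection is still regular with writhe $w$. Restrict the layering to the edges and apply Lemma~\ref{lem:leg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arc}]
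The mirror polygon has a projection of writhe $-w$, so Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:both}
\mtb(L)\geq w-\Phi(N),\qquad\mtb(\bar L)\geq-w-\Phi(N).
\end{equation}
The first claim follows from \eqref{eq:ng1} and the duality $\HKh^{i,j}(\bar L)\cong\HKh^{-i,-j}(L)$. The second follows from \eqref{eq:dp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
Let $N=s(L)$. If $L$ is alternating and nonsplit, then $\spn V_L=c$ \cite{Mur}. Adding \eqref{eq:ng2} for $L$ and for $\bar L$ gives $\mtb(L)+\mtb(\bar L)=-c-2$. By \eqref{eq:both}, we get $c\leq2\Phi(N)$.

Now suppose instead that $L$ is thin, meaning that $i-2j$ takes at most two values, differing by $2$, on the support of $\HKh(L)$. Put $c=\spn V_L$. The graded Euler characteristic of $\HKh(L)$ is $(q+q^{-1})V_L(q^2)$, so the support contains two points whose quantum gradings differ by $2c+2$. Since $i-j=\frac12(i+(i-2j))$, the values of $i-j$ at these points differ by at least $c$. Corollary~\ref{cor:arc} again gives $c\leq2\Phi(N)$.

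In either case, if $N\geq c$ there is nothing to prove. Otherwise $c\leq2N^{3/2}e^{A\sqrt{\log c}}$, and we solve for $N$.
\end{proof}

We remark that the alternating case can also be deduced from the arc index bound in Corollary~\ref{cor:arc}, using the equality $\alpha=c+2$ of \cite{MB,BP}. Corollary~\ref{cor:arc} also shows that every regular projection of an unknotted $N$-gon has writhe at most $\Phi(N)$ in absolute value.

\section{Layerings}\label{sec:layer}

The goal of this section is Proposition~\ref{prop:layer}. For a nonzero real polynomial $P$ on $\R^3$, write $Z(P)$ for its zero set, and call the finitely many components of $\R^3\setminus Z(P)$ the \textit{cells} of $P$. We need the case of lines in Guth's partitioning theorem.

\begin{theorem}[Guth \cite{Guth}]\label{thm:guth}
There is a constant $C_0\geq1$ with the following property. For every finite set $\mathcal E$ of lines in $\R^3$ and every integer $d\geq1$, there is a nonzero polynomial of degree at most $d$, each of whose cells meets at most $C_0|\mathcal E|/d^2$ of the lines.
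\end{theorem}

Let $P$ have degree at most $d$, and suppose that its homogeneous part of top degree does not vanish on the vertical direction. Then $P$ has at most $d$ zeros on each vertical line. Following \cite{AS}, with a small change to accommodate points of $Z(P)$, we define the \textit{level} of a point $p$ by
\[
h(p)=2\,\#\{\text{points of }Z(P)\text{ below }p\}+
\begin{cases}1&\text{if }P(p)=0,\\0&\text{otherwise.}\end{cases}
\]
Thus $0\leq h\leq2d$, and $h$ is odd exactly on $Z(P)$.

\begin{lemma}\label{lem:level}
\textup{(a)} If $p'$ lies above $p$, then $h(p')\geq h(p)$. If equality holds, then $p$ and $p'$ lie in the same cell.

\textup{(b)} Every nonvertical line $e$ contains a set of at most $d^2$ points such that $h$ is constant on each complementary interval.
\end{lemma}

\begin{proof}
Going up a vertical line, $h$ increases by one on reaching each zero of $P$ and by one on leaving it, and is otherwise constant. Hence equality in (a) means that the closed segment from $p$ to $p'$ misses $Z(P)$. This proves (a).

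For (b), parametrize $e$ affinely by $t$, and set $Q(t,u)=P(e(t)+u\,\partial_z)$. This polynomial has total degree at most $d$, and its leading coefficient as a polynomial in $u$ is a nonzero constant. Let $Q_1$ be the product of the distinct irreducible factors of $Q$ other than $u$. Then
\[
h(e(t))=2\,\#\{u<0\mid Q_1(t,u)=0\}+\varepsilon
\]
whenever $Q_1(t,0)\neq0$, where $\varepsilon$ is $1$ if $u$ divides $Q$ and is $0$ otherwise.

If $Q_1$ is constant, we are done. Otherwise $Q_1$ is squarefree and again has constant leading coefficient in $u$. The resultant of $Q_1$ and $\partial_uQ_1$ with respect to $u$ is therefore a nonzero polynomial in $t$, of degree at most $d(d-1)$. Also, $Q_1(t,0)$ is a nonzero polynomial of degree at most $d$. Away from the at most $d^2$ zeros of these two polynomials, the real roots of $Q_1(t,\cdot)$ are simple and nonzero, and they vary continuously with $t$. So the number of negative roots is locally constant there.
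\end{proof}

\begin{lemma}\label{lem:induct}
Fix an integer $d$ with $b=d^2/C_0>1$. Let $k\geq0$, and let $\mathcal E$ be a set of fewer than $b^k$ lines. For all vertical directions outside a proper algebraic subset, $\mathcal E$ has a layering in which every $\ell_e$ takes values in $[0,(2d+1)^k)$ and has total variation at most $6d^2(2d+1)^k$.
\end{lemma}

\begin{proof}
We induct on $k$. For $k=0$ the set $\mathcal E$ is empty.

Let $k\geq1$, and choose $P$ by Theorem~\ref{thm:guth}. For each cell $\tau$, the set $\mathcal E_\tau$ of lines meeting $\tau$ has fewer than $b^{k-1}$ elements. Neither $P$ nor the sets $\mathcal E_\tau$ depend on the vertical direction. We may therefore take any direction that is allowed for every $\mathcal E_\tau$, is not parallel to a line of $\mathcal E$, and is not a zero of the top degree part of $P$. Let $\ell^\tau$ be the layering of $\mathcal E_\tau$ given by induction, and put $R=(2d+1)^{k-1}$. For $p\in e\in\mathcal E$, define
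\[
\ell_e(p)=
\begin{cases}
R\,h(p)+\ell^\tau_e(p)&\text{if $p$ lies in the cell $\tau$,}\\
R\,h(p)&\text{if $p\in Z(P)$.}
\end{cases}
\]
These values lie in $[0,(2d+1)R)$.

Suppose that $p'\in e'$ lies above $p\in e$. If $h(p')>h(p)$, then
\[
\ell_{e'}(p')\geq R(h(p)+1)>\ell_e(p).
\]
If not, then by Lemma~\ref{lem:level}(a) the two points have the same level and lie in the same cell $\tau$. In this case $\ell_{e'}(p')>\ell_e(p)$ because $\ell^\tau$ is a layering.

It remains to bound the variation along a line $e$. Remove the at most $d^2$ points given by Lemma~\ref{lem:level}(b). On each remaining interval $h$ is constant. If $h$ is odd there, then $\ell_e$ is constant. If $h$ is even, then the interval lies in one cell $\tau$, and $\ell_e$ differs from $\ell^\tau_e$ by a constant. In particular $\ell_e$ is locally constant away from finitely many points.

Either $e\subset Z(P)$ or $P$ has at most $d$ zeros on $e$, so $e$ meets at most $d+1$ cells. The intervals therefore contribute at most $(d+1)\cdot6d^2R$ to the variation. Each removed point contributes at most $2(2d+1)R$. The total is at most
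\[
d^2R\,(10d+8)\leq6d^2(2d+1)R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
Take $d=\lceil C_0^{1/2}e^{\sqrt{\log N}}\rceil$, so that $b\geq e^{2\sqrt{\log N}}$. Let $k$ be the least integer with $b^k>N$. Then $k\leq1+\frac12\sqrt{\log N}$ and $b^k\leq bN$. Lemma~\ref{lem:induct} gives a layering of size at most
\[
6d^2(3d)^k=6d^2\,(3C_0^{1/2})^k\,b^{k/2}\leq6d^2\,(3C_0^{1/2})^k\,(bN)^{1/2}.
\]
Each of $d$, $b$ and $(3C_0^{1/2})^k$ is $e^{O(\sqrt{\log N})}$.
\end{proof}

\section{Examples}\label{sec:examples}

We now prove Theorem~\ref{thm:sharp}. The examples come from three interlaced families of parallel lines. Grids of this kind also give the lower bound of order $N^{3/2}$ for cutting depth cycles \cite{CEG}. To show that the interlacing cannot be removed by an isotopy, we measure it by hyperbolic volume. Let $v_8$ be the volume of the regular ideal octahedron.

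\begin{proposition}\label{prop:rods}
For each odd $k\geq1$ there is a hyperbolic link $L_k$ with volume $2v_8k^3$ and stick number $O(k^2)$.
\end{proposition}

\begin{proof}
Let $\mathcal R\subset\R^3$ be the union of the lines
\[
\R\times\{a\}\times\{b\},\qquad\{b\}\times\R\times\{a\},\qquad\{a\}\times\{b\}\times\R,
\]
where $a$ runs over the even integers and $b$ over the odd integers. These lines, which we call \textit{rods}, are pairwise disjoint. The set $\mathcal R$ is preserved by the group $W$ generated by reflections in the planes on which one coordinate is an integer.

The unit cube is a fundamental domain for $W$, and it meets $\mathcal R$ in three disjoint edges. Deleting these edges leaves a space homeomorphic, preserving faces, to a triangular bipyramid with its three equatorial vertices deleted. This bipyramid has a right-angled hyperbolic structure with those three vertices ideal. To see it, cut the regular ideal octahedron into eight congruent tetrahedra meeting at its center, and double one of them along its ideal face. Hence $(\R^3\setminus\mathcal R)/W$ is a complete hyperbolic orbifold of volume $v_8/4$.

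Let $\Gamma_k\subset W$ be generated by the half turns about the rods with $a\in2k\Z$ and $b\in k+2k\Z$. Up to scale, this is the group of \cite[Example 13.1.5]{Th}. It has the cube $[-k,k]^3$ as a fundamental domain, with each face folded along a line that bisects it. The quotient $\R^3/\Gamma_k$ is $S^3$. The points with nontrivial stabilizer are those on the axes of the half turns, and their image is the Borromean rings.

Since the axes are rods, $\Gamma_k$ acts freely on $\R^3\setminus\mathcal R$, and the image of $\mathcal R$ in $S^3$ is a link $L_k$. The index of $\Gamma_k$ in $W$ is $8k^3$. So $S^3\setminus L_k$ is hyperbolic with volume $2v_8k^3$.

To count sticks, rescale the fundamental domain to $[-1,1]^3$. The folding is then independent of $k$. Fix a piecewise linear homeomorphism from the folded cube to the boundary $\Sigma$ of a $4$-simplex. The rods meet the cube in $O(k^2)$ segments, and each maps to a path with a bounded number of edges. Thus $L_k$ is a polygonal link in $\Sigma$ with $O(k^2)$ edges.

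Inside one facet of $\Sigma$, choose a small homothetic copy $T$ of that facet which misses $L_k$. The closure of $\Sigma\setminus T$ is a ball made of four tetrahedra and four truncated pyramids, in a combinatorial pattern independent of $k$. It therefore embeds in $\R^3$ by a map that is linear on each of a bounded number of simplices. The image of $L_k$ still has $O(k^2)$ edges.
\end{proof}

Next we compare volume with arc index. An estimate of the following form is known for petal diagrams; see \cite{EZ}. We include a proof for grid diagrams.

\begin{lemma}\label{lem:vol}
A hyperbolic link with a grid diagram of size $n$ has volume $O(n\log n)$.
\end{lemma}

\begin{proof}
Let $2^m$ be the least power of two that is at least $n$. Draw the grid diagram in the square $S=[0,2^m]^2$, with its $2n$ corners at points whose coordinates lie in $\Z+\frac12$. Its arcs are \textit{rows}, parallel to the $x$ axis, and \textit{columns}, parallel to the $y$ axis.

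For $0\leq r\leq m$, cut $S$ into $2^r$ equal strips parallel to the $x$ axis. Let $G_r$ be the graph formed by the boundaries of these strips together with, for each corner, the segment through that corner which crosses its strip in the $y$ direction. We count the corners as vertices of $G_r$. Then $G_0$ contains all the columns. Let $G_{m+1}$ be the union of $G_m$ and the rows, and let $G_{-1}$ be empty.

Each $G_r$ with $r\geq0$ cuts $S$ into rectangles. Each union $G_{r-1}\cup G_r$ is a plane graph with $O(n)$ vertices and edges. Indeed, for $1\leq r\leq m$, a segment through a corner in $G_{r-1}$ crosses just one new strip boundary, and it contains the corresponding segment of $G_r$. For $r=m+1$, each row joins the only two corners in its strip.

We now decompose $S^3$ into cells. The $3$-cells are the boxes $F\times[r,r+1]$, where $0\leq r\leq m$ and $F$ is a rectangle of $G_r$, together with the exterior of $S\times[0,m+1]$. We subdivide $S\times\{r\}$ by $G_{r-1}\cup G_r$, and the walls $G_r\times[r,r+1]$ by the vertices of $G_r$. This regular cell complex has $O(n\log n)$ edges, and each edge lies on at most four $2$-cells. Its barycentric subdivision therefore has $O(n\log n)$ tetrahedra.

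Up to mirroring, the link is a subcomplex: it consists of the columns at height $0$, the rows at height $m+1$, and the vertical segments over the corners. After two further barycentric subdivisions, its exterior is triangulated by $O(n\log n)$ tetrahedra. The volume of a hyperbolic link is a fixed multiple of the relative Gromov norm of its exterior \cite[Chapter 6]{Th}, and this norm is at most the number of tetrahedra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The upper bound for $\alpha_N$ is Corollary~\ref{cor:arc}, and the upper bound for $V_N$ then follows from Lemma~\ref{lem:vol}.

For the lower bounds, Proposition~\ref{prop:rods} lets us choose an odd $k$, comparable to $N^{1/2}$, with $s(L_k)\leq N$. Then $V_N\geq\vol(L_k)=2v_8k^3$. By Lemma~\ref{lem:vol}, $\alpha(L_k)\log\alpha(L_k)$ is at least a constant multiple of $k^3$. Hence $\alpha_N\geq\alpha(L_k)$ is at least a constant multiple of $N^{3/2}/\log N$.
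\end{proof}

By \eqref{eq:dp}, the links $L_k$ also show that the exponent $3/2$ in Theorem~\ref{thm:main} cannot be lowered. They have many components, and we do not know whether the lower bounds in Theorem~\ref{thm:sharp} hold for knots.

\end{document}
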